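\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\fH}{{\mathfrak H}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[Divisibility in large families]{Divisibility of the square of a
polarization on abelian varieties with more than $3g-3$ moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
On a Jacobian of dimension $g$, the integral class $\Theta^2/2$ is
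algebraic, and Jacobians have $3g-3$ moduli. We show that no Hodge
generic family of principally polarized abelian varieties with more
moduli has this property. We also find all polarization types for which
the very general abelian variety satisfies the integral Hodge conjecture
in degree 4.
\end{abstract}
\maketitle

\section{Introduction}
Let $(X,L)$ be a polarized complex abelian variety of dimension $g$. Its
cohomology is an exterior algebra, so $L^k/k!$ is an integral Hodge
class. For a Jacobian with its principal polarization, all these classes
are algebraic by Poincar\'e's formula. Engel, de Gaay Fortman and
Schreieder \cite{EGFS} proved that on a very general principally
polarized abelian variety of dimension $g\ge 4$, no odd multiple of
$L^k/k!$ is algebraic for $2\le k\le g-1$. This disproved the integral
Hodge conjecture for abelian varieties. Engel and Schreieder \cite{ES}
extended the divisibility to all primes $p\le (k+1)/2$.

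The locus in $\sA_g$ where $L^2/2$, or the minimal curve class
$L^{g-1}/(g-1)!$, is algebraic is therefore a countable union of proper
subvarieties. It is dense, and it contains every direct factor of a
product of Jacobians (\cite{BF}). How large can its components be? The
criterion of \cite{EGFS} applies to families with a maximal degeneration
of a prescribed kind. To our knowledge, the only bound available was
$\frac{g(g+1)}2-1$.

We answer the question for the Hodge generic components, that is, those
contained in no proper special subvariety. The largest possible dimension
is $3g-3$, the dimension of the Jacobian locus. On the very general member
of \emph{any} Hodge generic family with more than $3g-3$ moduli, $L^2/2$
is not algebraic (Theorem \ref{main}). Neither is the minimal curve
class, and the abelian variety is not a direct factor of a product of
Jacobians, even up to an isogeny of odd degree (Theorem \ref{curves}).
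Nothing is assumed about the degenerations of the family. Theorem
\ref{main} also allows non-principal polarizations. As a consequence, a
very general abelian variety of type $(1,d_2,\ldots,d_g)$, $g\ge 4$,
satisfies the integral Hodge conjecture in degree 4 if and only if $d_3$
is even (Theorem \ref{types}).

The proof plays two statements on normal functions against each other. On
a general abelian threefold with a polarization of odd degree, a cycle $Z$
whose class is an odd multiple of $L^2/2$ always behaves like a curve of
genus 3: the primitive Abel--Jacobi invariant of $Z-(-1)^*Z$ has infinite
order (Theorem \ref{three}). We deduce this from a parity identity between
eight of B. Harris's harmonic volumes (\cite{H}). On the other hand, over
a Hodge generic family with more than $3g-3$ moduli, all such invariants
are torsion (Theorem \ref{rigid}). For the whole moduli space this is due
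to Nori (see \cite{Ha}). The two statements meet on the members of the
family which contain an abelian threefold.

An obstruction of this quadratic kind to the divisibility of $L^2$ by 2
occurs in Esnault's work on Jacobian surfaces over non-closed fields,
where it is a theta characteristic (\cite{E}, Remark 4.1). The
infinitesimal method for producing non-simple members of a family is that
of Colombo and Pirola \cite{CP}. The use of Ax--Schanuel theorems to
verify its hypothesis is due to Eterovi\'c and Scanlon \cite{EtS} and to
Khelifa and Urbanik \cite{KU}. We need the mixed Ax--Schanuel theorem of
Gao and Klingler \cite{GK} and Chiu \cite{Ch}.

\section{Harmonic volumes}
All varieties are complex. We write $L$ both for a polarization and for
its class, and $(d_1,\ldots,d_g)$, with $d_i\mid d_{i+1}$, for its type.
For a polarized abelian variety $(X,L)$ we set
\[
P(X)=H^3(X,\R)/L\wedge H^1(X,\R).
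\]
A homologically trivial cycle $Z\in CH^2(X)$ has an Abel--Jacobi
invariant in the intermediate Jacobian $H^3(X,\R)/H^3(X,\Z)$. We denote by
$\nu(Z)$ its image in the quotient of $P(X)$ by the image of $H^3(X,\Z)$.

\begin{thm}\label{three}
Let $T$ be a smooth connected variety and $\sB\to T$ an abelian scheme of
relative dimension $3$, with a polarization $L$ of odd degree. Assume that
$T$ dominates the corresponding moduli space. Let $Z\in CH^2(\sB)$ have
class $mL^2/2$ on the fibres, with $m$ odd. Then
$\nu(Z_t-(-1)^*Z_t)$ has infinite order for some $t\in T$.
\end{thm}

\begin{proof}
We first work on one fibre $B$, with a $1$-cycle $Z=\sum n_jC_j$ of class
$mL^2/2$. We regard an element of $H=H^1(B,\Z)$ both as an invariant
$1$-form and as a homomorphism $B\to\R/\Z$. The alternating form
$e(x,y)=\int_Z x\wedge y$ on $H$ is proportional to the form dual to $L$.
There is a basis $a_1,b_1,a_2,b_2,a_3,b_3$ of $H$ in which the only
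non-zero products are
\[
e(a_i,b_i)=-e(b_i,a_i)=e_i,\qquad e_i=md_1d_2d_3/d_i .
\]
The integers $e_i$ are odd.

Call $x=(x_1,x_2,x_3)\in H^3$ \emph{isotropic} if $e(x_i,x_j)=0$ for all
$i,j$. Such a triple is a homomorphism $x:B\to\T=\R^3/\Z^3$ for which
$x_*Z$ is homologous to zero. Choose a $3$-chain $\Gamma$ in $\T$ with
$\partial\Gamma=x_*Z$. The harmonic volume
\[
I_Z(x)=\int_\Gamma dt_1\wedge dt_2\wedge dt_3\in\R/\Z
\]
does not depend on $\Gamma$. We prove three formulae for it.

\smallskip
\emph{The parity identity.} The definition makes sense for any piecewise
smooth $2$-cycle $Z_0$ homologous to $Z$. If $Z-Z_0=\partial\Sigma$ in
$B$, then
\begin{equation}\label{linear}
I_Z(x)-I_{Z_0}(x)=\int_\Sigma x_1\wedge x_2\wedge x_3 .
\end{equation}
We take $Z_0=\sum e_kT_k$, where $T_k$ is the real $2$-torus on which all
coordinates other than $a_k,b_k$ vanish, oriented by $a_k\wedge b_k$. For
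a symmetric integral $3\times 3$ matrix $M$, the triple $x(M)$ given by
\[
x_i(M)=a_i+e_i\sum_k M_{ik}b_k
\]
is isotropic, and so is $b=(b_1,b_2,b_3)$. We claim that
\begin{gather}\label{model}
I_{Z_0}(x(M))=\frac{e_1e_2e_3}{2}\,
(M_{12}M_{13}+M_{12}M_{23}+M_{13}M_{23}),\\
I_{Z_0}(b)=0.\notag
\end{gather}
The second equality holds because $b$ maps each $T_k$ to a circle. For
$u,v\in\Z^3$, let $[u,v]$ be the $2$-cycle
$\R^2/\Z^2\to\T$, $(s,t)\mapsto su+tv$. The prism
\[
(s,t,t')\mapsto su+tv+t'v',\qquad s\in\R/\Z,\quad 0\le t'\le t\le 1,
\]
has boundary $\pm([u,v]+[u,v']-[u,v+v'])$ and volume
$\pm\frac12\det(u,v,v')$. Let $\epsilon_1,\epsilon_2,\epsilon_3$ be the
standard basis of $\Z^3$. Then $x(M)_*T_1=[\epsilon_1,v]$, with
$v_i=e_iM_{i1}$. A prism of volume $\pm\frac12v_2v_3$ replaces this cycle
by
\[
[\epsilon_1,v_1\epsilon_1+v_2\epsilon_2]+[\epsilon_1,v_3\epsilon_3],
\]
which is supported in the union $\T'$ of the three coordinate $2$-tori of
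$\T$. We do the same for $T_2$ and $T_3$. As $H_2(\T',\Z)=H_2(\T,\Z)$, the
cycle so obtained from $x(M)_*Z_0$ bounds in $\T'$, and contributes no
volume. Adding the three prisms with multiplicities $e_k$ gives
\eqref{model}.

Let $E_{ij}$ be the symmetric matrix with entry 1 at $(i,j)$ and $(j,i)$,
and 0 elsewhere. For a function $f$ of $M$, set
\begin{align*}
\Delta_1f&=f(E_{12}+E_{13})-f(E_{12})-f(E_{13})+f(0),\\
\Delta_2f&=f(E_{11}+E_{23})-f(E_{11})-f(E_{23})+f(0).
\end{align*}
Expanding $w(M)=x_1(M)\wedge x_2(M)\wedge x_3(M)$, one finds
\begin{align*}
\Delta_1w&=e_1b_1\wedge(e_2\,a_3\wedge b_3-e_3\,a_2\wedge b_2),\\
\Delta_2w&=-\Delta_1w-e_1e_2e_3\,b_1\wedge b_2\wedge b_3 .
\end{align*}
By \eqref{linear}, the left side of the following formula is thus the same
for $Z$ and for $Z_0$. By \eqref{model} we obtain
\begin{equation}\label{parity}
(\Delta_1+\Delta_2)\,I_Z(x(M))+e_1e_2e_3\,I_Z(b)
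=\frac{e_1e_2e_3}{2}=\frac12\quad\text{in }\R/\Z .
\end{equation}

\smallskip
\emph{An isoperimetric inequality.} Give $B$ the flat K\"ahler metric of
class $L$, and let $|x_i|$ be the pointwise norm of the form $x_i$. Put
$\delta=\sum|n_j|\,(L\cdot C_j)$. We claim that
\begin{equation}\label{iso}
{\rm dist}(I_Z(x),\Z)\le 3\delta\,(|x_1|^2+|x_2|^2+|x_3|^2).
\end{equation}
The area of $C_j$ is $L\cdot C_j$. Hence the current $x_*Z$ has mass at
most $\mu=\delta\sum|x_i|^2$. As a current, $\Gamma$ is given by an
integrable function $N:\T\to\Z$, and $I_Z(x)=\int N$. The equation
$\partial\Gamma=x_*Z$ shows that the three partial derivatives of $N$ are
measures of mass at most $\mu$. Thus
$\int|N(p+h)-N(p)|\,dp\le 3\mu$ for every $h\in[0,1]^3$. Averaging over
$h$, we find a point $q$ with $\int|N(p)-N(q)|\,dp\le3\mu$. As $N(q)$ is
an integer, \eqref{iso} follows.

\smallskip
\emph{The Abel--Jacobi invariant.} Write $Z-(-1)^*Z=\partial\Sigma$. The
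chains $x_*\Sigma$ and $\Gamma-(-1)_*\Gamma$ have the same boundary, and
$-1$ reverses the orientation of $\T$. So if $\lambda\in H^3(B,\R)$
represents the Abel--Jacobi invariant of $Z-(-1)^*Z$, then
\begin{equation}\label{aj}
2I_Z(x)=\int_\Sigma x_1\wedge x_2\wedge x_3
=\pm\int_B\lambda\wedge x_1\wedge x_2\wedge x_3\quad\text{in }\R/\Z .
\end{equation}
Isotropy gives $L\wedge x_1\wedge x_2\wedge x_3=0$, so the right side
depends only on the image of $\lambda$ in $P(B)$. In particular
$I_Z(x)\in\Q/\Z$ if $\nu(Z-(-1)^*Z)$ is torsion.

\smallskip
We now let $B$ vary, and assume that $\nu(Z_t-(-1)^*Z_t)$ is torsion for
all $t$. Let $\sA$ be the moduli space with a level structure which makes
it fine. It is a quotient of the Siegel space $\fH_3$. After passing to a
cover, to a subvariety and to an open subset, we may assume that $T$ is
finite \'etale over a dense Zariski open subset of $\sA$. We may also
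assume that $Z$ is a linear combination of smooth projective families of
curves mapping to $\sB$. Then $\delta$ does not depend on $t$.

Let $\tilde T$ be a connected component of $T\times_{\sA}\fH_3$. It is a
covering space of the complement of a proper analytic subset of $\fH_3$.
This complement is connected, so $\tilde T$ has dense image in $\fH_3$.
Over $\tilde T$, the lattice $H$ and the form $e$ are constant. For an
isotropic triple $x$, the function $t\mapsto I_{Z_t}(x)$ is continuous. It
takes values in $\Q/\Z$ by \eqref{aj}, thus it is constant.

The $x_i$ lie in a Lagrangian subspace of $H_\R$. For every
$\varepsilon>0$, some symplectic automorphism of $H_\R$ is multiplication
by $\varepsilon$ on this subspace. Hence $\sum|x_i|^2$ takes arbitrarily
small values on $\fH_3$, and therefore on $\tilde T$. By \eqref{iso}, the
constant $I_{Z_t}(x)$ is zero. This holds for every isotropic $x$, which
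contradicts \eqref{parity}.
\end{proof}

\section{Normal functions}
Let $g\ge4$, and let $\sA$ be a fine moduli space of $g$-dimensional
abelian varieties with a polarization of type $(d_1,\ldots,d_g)$ and a
level structure. Let $S$ be a smooth connected quasi-projective variety
with a quasi-finite map to $\sA$, and let $\sX\to S$ be the induced
abelian scheme. We assume that $S$ is \emph{Hodge generic}, which means
that some fibre has Mumford--Tate group $GSp_{2g}$.

We use three facts about an admissible graded-polarized integral variation
of mixed Hodge structure $\W$ on a smooth connected quasi-projective
variety $S$. Denote by $G$ its algebraic monodromy group, the identity
component of the Zariski closure of the monodromy.
\begin{itemize}
\item[(a)] The invariants of the monodromy form a mixed Hodge substructure
of every fibre (\cite{SZ}, \cite{A}).
\item[(b)] Outside a meagre subset of $S$, the Mumford--Tate group of the
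fibre is a fixed group, which contains those of all the other fibres. It
has $G$ as a normal subgroup (\cite{A}, Lemma 4 and Theorem 1). We call
the points with this Mumford--Tate group \emph{generic for $\W$}.
\item[(c)] (Ax--Schanuel, \cite{GK}, \cite{Ch}.) Let $\tilde S$ be the
universal cover of $S$, and let $\Phi:\tilde S\to\check D$ be the period
map, where $\check D$ is the $G(\C)$-orbit of a Hodge filtration. Let
$Y\subset\check D$ be an algebraic subvariety, and let
$\sY\subset\Phi^{-1}(Y)$ be an irreducible analytic germ. If
${\rm codim}_{\tilde S}\,\sY<{\rm codim}_{\check D}\,Y$, then the image of
$\sY$ lies in a proper weakly special subvariety of $S$. This is an
irreducible algebraic subvariety whose algebraic monodromy group is
strictly smaller than $G$.
\end{itemize}

\begin{thm}\label{rigid}
Assume that $\dim S>3g-3$.
\begin{itemize}
\item[(i)] If $Z\in CH^2(\sX)$ is homologically trivial on the fibres,
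then $\nu(Z_s)$ is torsion for every $s\in S$.
\item[(ii)] If $d_3$ is odd, there are a smooth connected variety $T$ over
$S$ and an abelian subscheme $\sB\subset\sX_T$ of relative dimension $3$,
such that $L|_{\sB}$ has odd degree and $T$ dominates the moduli space of
$(\sB,L|_{\sB})$.
\end{itemize}
\end{thm}

\begin{proof}
Over $\tilde S$ we identify $H_1(X_s,\Z)$ with a fixed lattice $\Lambda$.
We put $V=\Lambda_\R$ and $P=\bigwedge^3V^*/L\wedge V^*$. The
representation $P$ of $Sp(V)$ is absolutely irreducible. The complex
structure of $X_s$ is given by the Lagrangian subspace
$F_s=\ker(V_\C\to{\rm Lie}\,X_s)$. It is a point of the Siegel space
$\fH$, which is open in the Lagrangian Grassmannian $\check\fH$.

\smallskip
\emph{Two variations.} The first one is $\W_0=H_1(X_s)$. Let $S'\subset S$
be an irreducible subvariety of positive dimension through a point which
is generic for $\W_0$. The period map is not constant on $S'$, so the
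monodromy of a desingularization of $S'$ is infinite. By (b), its
algebraic monodromy group is normal in $GSp(V)$. Thus it is $Sp(V)$. This
applies to $S$ itself. So for $\W_0$ we have $G=Sp(V)$ and
$\check D=\check\fH$.

The second variation is defined only if (i) fails for some $Z$. The
normal function $\nu(Z_s)$ defines an extension of $\Z$ by a lattice in
$P(2)$, which is admissible (\cite{Sa}). Let $\W_1$ be the direct sum of
this extension and $\W_0$. Its group $G\subset P\rtimes Sp(V)$ maps onto
$Sp(V)$, so $G\cap P$ is $0$ or $P$. If it were $0$, then $G$ would be
semisimple. The extension of rational local systems would split on a
finite cover of $S$. As $P$ has no invariants, (a) would show that the
splitting respects the Hodge structures. Then $\nu(Z_s)$ would be torsion
for all $s$. Hence $G=P\rtimes Sp(V)$, and
\[
\check D=\{(F,v):\ F\in\check\fH,\ v\in P_\C/F^2P_\C\},\qquad
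\Phi(s)=(F_s,\lambda(s)).
\]
Here $F^\bullet P_\C$ is the filtration induced by $F$, and
$\lambda:\tilde S\to P$ is a real analytic lift of $\nu(Z_s)$.

For both variations we claim the following. If $Y\subset\check D$ is
algebraic, and $\sY\subset\Phi^{-1}(Y)$ is an irreducible germ of positive
dimension at a generic point, then
\begin{equation}\label{typical}
{\rm codim}_{\tilde S}\,\sY\ge{\rm codim}_{\check D}\,Y .
\end{equation}
Otherwise (c) gives a subvariety $S'$ of positive dimension through a
generic point, with algebraic monodromy group $G'\neq G$. We saw that $G'$
maps onto $Sp(V)$. This settles the case of $\W_0$. For $\W_1$, the group
$G'$ is normal in $G$ by (b). So it contains $[G',P]=P$, and again $G'=G$.
This proves \eqref{typical}.

\smallskip
\emph{Subspaces of dimension $3$.} Let $\sK$ be the set of $3$-dimensional
subspaces $K\subset V_\C$ which are contained in some $F\in\fH$. It is
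open in the Grassmannian of isotropic $3$-planes, which has dimension
$6g-12$. For $K\in\sK$ one has $K\oplus\bar K=U_\C$, where $U=U(K)$ is a
$6$-dimensional symplectic subspace of $V$. The map $K\mapsto U(K)$ is a
fibre bundle over the real Grassmannian of such subspaces. Its fibre is
the Siegel space $\fH(U)$ of $U$.

A Lagrangian $F$ containing $K$ is the sum of $K$ and of a Lagrangian in
$U_\C^\perp$. Thus
\[
Y_K=\{F\in\check\fH:\ K\subset F\}
\]
has codimension $\frac{g(g+1)}2-\frac{(g-3)(g-2)}2=3g-3$. For
$F\in Y_K\cap\fH$, the subspace $U$ is stable under the complex structure
defined by $F$, and the induced complex structure depends only on $K$.

Consider the connected complex manifold
\[
\sI=\{(s,K)\in\tilde S\times\sK:\ K\subset F_s\}
\]
of dimension $\dim S+3g-9$, and its projection $\pi:\sI\to\sK$. The fibre
$\pi^{-1}(K)$ is the preimage of $Y_K$ in $\tilde S$. If $\pi$ were
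nowhere a submersion, all its non-empty fibres would have codimension less
than $3g-3$ in $\tilde S$ at each of their points. At a generic point this
contradicts \eqref{typical} for $\W_0$. So $\pi$ is a submersion on a
non-empty open subset $\sI^\circ$. There its fibres have dimension
\begin{equation}\label{positive}
\dim S-(3g-3)>0 .
\end{equation}

Let $(s,K)\in\sI^\circ$, and suppose that $U=U(K)$ is rational. The set
$\tilde S_U$ of points of $\tilde S$ at which $U$ is a complex subspace is
identified with $\pi^{-1}(\fH(U))$. Near $s$ it is therefore a manifold,
and it maps submersively to $\fH(U)$. An integral multiple of the
orthogonal projector onto $U$ is an endomorphism of $X_s$, and
$\tilde S_U$ is the locus where it remains an endomorphism. The scheme of
endomorphisms of $\sX/S$ is unramified and locally of finite type over
$S$. So we obtain a smooth connected variety $T$ over $S$, with a point at
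which its analytic germ is $(\tilde S_U,s)$. The image of the endomorphism
is an abelian subscheme
\begin{equation}\label{sub}
\sB\subset\sX_T,\qquad H_1(B_s,\Z)=U\cap\Lambda .
\end{equation}
After a finite \'etale cover, $\sB$ has a level structure. The map from
$T$ to the moduli space of $\sB$ is then a submersion at the given point.
In particular it is dominant.

\smallskip
\emph{Proof of} (ii). The subspaces $U(K)$ with $(s,K)\in\sI^\circ$ form
an open set. Choose a rational one, with basis
$v_1,\ldots,v_6\in\Lambda$. As $d_3$ is odd, there are
$u_1,\ldots,u_6\in\Lambda$ whose Gram determinant for $L$ is odd. For a
large integer $N$, the vectors $u_i+2Nv_i$ span a subspace $U$ in our open
set, and their Gram determinant is still odd. So $L$ has odd determinant
on $U\cap\Lambda$, and \eqref{sub} is the required family.

\smallskip
\emph{Proof of} (i). Assume that (i) fails, so that $\W_1$ and $\lambda$
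are defined. For a symplectic subspace $U$ of dimension 6, restriction of
forms gives a surjection
\[
r_U:P\to P(U)=\textstyle\bigwedge^3U^*/L|_U\wedge U^* .
\]
We claim that for every $(s,K)\in\sI^\circ$,
\begin{equation}\label{constant}
r_{U(K)}\circ d\lambda=0\quad\text{on the tangent space at $s$ to }
\pi^{-1}(K).
\end{equation}

Suppose first that $U=U(K)$ is rational, and that the abelian threefold
$B$ defined by $K$ has Mumford--Tate group $GSp_6$. Near $s$, the fibre
$\pi^{-1}(K)$ is a fibre of the map from $T$ to the moduli space of $\sB$.
This is an algebraic variety over which $\sB$ is the constant abelian
scheme $B$. Hence the cycles $Z_t|_B$, for $t\in\pi^{-1}(K)$ near $s$, are
algebraically equivalent. The Abel--Jacobi invariants of their differences
lie in the subtorus defined by the largest rational Hodge substructure of
$H^3(B)$ of type $\{(2,1),(1,2)\}$. This substructure is $L\wedge H^1(B)$,
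because $P(B)$ is irreducible and has a non-zero part of type $(3,0)$. So
$\nu(Z_t|_B)$ is constant. It is represented by $r_U\lambda(t)$, which
gives \eqref{constant} in this case.

The subspaces $K$ just considered are dense in $\sK$. As $\pi$ is open on
$\sI^\circ$, their preimage is dense in $\sI^\circ$. Condition
\eqref{constant} is closed, so it holds on all of $\sI^\circ$.

Now choose $(s,K)\in\sI^\circ$ with $s$ generic for $\W_1$. Let $\sY$ be
the germ of $\pi^{-1}(K)$ at $s$, and put $U=U(K)$. For $F\in Y_K$, the
map $r_U$ respects the Hodge filtrations, and the filtration on $P(U)_\C$
does not depend on $F$. We can thus define an algebraic subvariety of
$\check D$ by
\[
Y=\{(F,v):\ F\in Y_K,\ \ r_U(v)=r_U\lambda(s)\ \text{ in }
P(U)_\C/F^2P(U)_\C\}.
\]
Since $r_U$ is surjective and $P(U)_\C/F^2P(U)_\C$ has dimension 7, the
codimension of $Y$ is $3g+4$. By \eqref{constant} one has
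$\Phi(\sY)\subset Y$. But $\sY$ has codimension $3g-3$, and positive
dimension by \eqref{positive}. This contradicts \eqref{typical} for
$\W_1$.
\end{proof}

\section{$2$-divisibility}
A point of an irreducible variety is very general if it lies outside a
suitable countable union of proper closed subvarieties.

\begin{thm}\label{main}
Let $S$ be an irreducible Hodge generic subvariety of the moduli space of
abelian varieties of dimension $g\ge4$ with a polarization of type
$(d_1,\ldots,d_g)$. Assume that $d_3$ is odd and that $\dim S>3g-3$. Then
for a very general $(X,L)$ in $S$, no odd multiple of
$L^2/2\in H^4(X,\Z)$ is algebraic.
\end{thm}

\begin{proof}
Assume the contrary. The relative Hilbert scheme has countably many
components. So after replacing $S$ by a smooth connected variety which is
quasi-finite and dominant over it, we have an abelian scheme $\sX\to S$ as
in Section 3, and a cycle $Z\in CH^2(\sX)$ whose class on the fibres is
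$mL^2/2$, with $m$ odd. The cycle $Z-(-1)^*Z$ is homologically trivial on
the fibres. By Theorem \ref{rigid} (i), $\nu(Z_s-(-1)^*Z_s)$ is torsion
for every $s$.

Let $\sB\subset\sX_T$ be given by Theorem \ref{rigid} (ii), and let
$Z'\in CH^2(\sB)$ be the pull-back of $Z$. Its class on the fibres is
$m(L|_{\sB})^2/2$. By functoriality of the Abel--Jacobi map,
$\nu(Z'_t-(-1)^*Z'_t)$ is torsion for every $t\in T$. This contradicts
Theorem \ref{three}.
\end{proof}

\begin{thm}\label{curves}
Let $S\subset\sA_g$, $g\ge 4$, be an irreducible Hodge generic subvariety
with $\dim S>3g-3$, and let $(X,L)$ be a very general principally
polarized abelian variety in $S$. Then the class of every $1$-cycle on $X$
is an even multiple of $L^{g-1}/(g-1)!$. There is no abelian variety $X'$
for which $X\times X'$ admits an isogeny of odd degree to a product of
Jacobians.
\end{thm}

\begin{proof}
Put $\gamma=L^{g-1}/(g-1)!$. As $X$ has Mumford--Tate group $GSp_{2g}$,
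the class of a $1$-cycle $\sum n_jC_j$ is $m\gamma$ for some integer $m$.
Let $(J_j,\Theta_j)$ be the Jacobian of the normalization of $C_j$. Let
$f_j:J_j\to X$ be the induced homomorphism, and $f_j^\vee:X\to J_j$ its
dual. The endomorphism $f_jf_j^\vee$ depends linearly on the class of
$C_j$, and $\gamma$ corresponds to the identity. Thus
$\sum n_jf_jf_j^\vee=m$, which means that
\[
\sum n_jD_j=mL,\qquad D_j=(f_j^\vee)^*\Theta_j .
\]
Each $D_j^2/2$ is algebraic by Poincar\'e's formula. Hence so is
\[
m^2L^2/2=\sum n_j^2\,D_j^2/2+\sum_{i<j}n_in_j\,D_iD_j .
\]
By Theorem \ref{main}, $m$ is even.

An isogeny of odd degree from $X\times X'$ to a product of Jacobians $J$
yields homomorphisms $i:X\to J$ and $p:J\to X$ such that $pi$ is
multiplication by an odd integer $n$. The integral Hodge conjecture for
$1$-cycles holds on $J$ (\cite{BF}). So $i_*\gamma$ is algebraic, and then
$p_*i_*\gamma=n^2\gamma$ is algebraic. This contradicts the first
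assertion.
\end{proof}

For the whole moduli space the condition on $d_3$ is also necessary. We
may divide $L$ by $d_1$, so we take $d_1=1$.

\begin{thm}\label{types}
Let $(X,L)$ be a very general polarized abelian variety of dimension
$g\ge4$ and type $(1,d_2,\ldots,d_g)$. The quotient of the group of Hodge
classes in $H^4(X,\Z)$ by the subgroup of algebraic classes is $\Z/2$ if
$d_3$ is odd, and is zero if $d_3$ is even.
\end{thm}

\begin{proof}
The rational Hodge classes in degree 4 are the multiples of $L^2$. Writing
$L=\sum d_i\,a_i\wedge b_i$ in a basis of $H^1(X,\Z)$, one sees that the
integral ones are generated by $c=L^2/2d_2$.

Let $f:X'\to X$ be an isogeny of degree $r$ such that $f^*L=NL'$ for an
integer $N$ and a line bundle $L'$. The pull-back to $X'$ of the vector
bundle $f_*L'$ is a sum of $r$ translates of $L'$. So the following two
classes are algebraic:
\begin{equation}\label{chern}
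f_*(L'^2)=\frac{r}{N^2}\,L^2,\qquad
c_2(f_*L')=\binom r2\frac{L^2}{N^2}.
\end{equation}
For the sublattice $a_1\equiv0\bmod d_2$ of $H_1(X,\Z)$, we can take
$r=N=d_2$. The classes \eqref{chern} are then $2c$ and $(d_2-1)c$. Thus
$2c$ is always algebraic, and $c$ is algebraic if $d_2$ is even. If $d_2$
is odd and $d_3$ is even, we use the sublattice
$a_1\equiv a_2\equiv0\bmod2$, with $r=4$ and $N=2$. The second class in
\eqref{chern} is $3d_2c$, so $c$ is again algebraic.

If $d_3$ is odd, Theorem \ref{main} applies, since $g(g+1)/2>3g-3$ for
$g\ge4$. It shows that $d_2c=L^2/2$, and hence $c$, is not algebraic.
\end{proof}

\section{Remarks}
\begin{rmk}
The bound $3g-3$ is optimal for every $g\ge4$. The Jacobian locus is Hodge
generic of this dimension, and both $L^2/2$ and $L^{g-1}/(g-1)!$ are
algebraic along it. So the inequality cannot be weakened in Theorems
\ref{main} and \ref{curves}. The same holds for Theorem \ref{rigid} (i):
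the Fourier transform of the Ceresa cycle has a component of codimension
2, and by \cite{Ce} its invariant $\nu$ has infinite order on a very
general Jacobian. We do not know whether every Hodge generic family of
dimension $3g-3$ along which $L^2/2$ is algebraic consists, in the
principally polarized case, of abelian varieties isogenous to Jacobians.
\end{rmk}

\begin{rmk}
A Prym--Tyurin variety of exponent $m$ contains a curve whose class is $m$
times the minimal class. By Theorem \ref{curves}, a Hodge generic family
of Prym--Tyurin varieties of odd exponent has at most $3g-3$ moduli,
however large the exponent and the genus of the curves. The parity
matters. Classical Prym varieties have exponent 2, and they have $3g$
moduli for $g\ge5$.
\end{rmk}

\begin{rmk}
When $d_4$ is odd, the non-algebraicity in Theorem \ref{types} can also be
deduced from \cite{EGFS}. One specializes to a product with a
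$4$-dimensional factor, and uses an isogeny of odd degree to a principally
polarized fourfold. That argument does not reach the types with $d_3$ odd
and $d_4$ even. The first of them is $(1,1,1,2)$. A very general fourfold
of this type violates the integral Hodge conjecture in degree 4, while its
dual, which has type $(1,2,2,2)$, satisfies it.
\end{rmk}

\begin{rmk}
Theorem \ref{main} says nothing about families with at most $3g-3$ moduli.
For instance, intermediate Jacobians of cubic threefolds have $g=5$ and 10
moduli. The non-algebraicity of their minimal class, proved in
\cite{EGFS}, does not follow from it. Families which are not Hodge generic
are not covered either.
\end{rmk}

\bibliographystyle{plain}
\renewcommand\refname{References}
\end{document}
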